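\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\OO{\mathcal O}
\def\TT{\mathcal T}
\def\GG{\mathcal G}
\def\pp{\mathfrak p}
\def\Mb{\overline{\mathcal M}}

\begin{document}

\title[Optimal transversality of the isomonodromy foliation]{Optimal transversality of the isomonodromy foliation to the locus of unstable bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heu and Loray proved that the isomonodromy foliation of rank $2$ connections over genus $2$ curves is transversal to the locus of unstable bundles. We extend this to every rank and every genus $g\ge2$, by finding the optimal lower bound for the number of transversal directions in terms of the gaps between Harder--Narasimhan slopes. The bound is positive exactly when some gap exceeds $\frac{2g-2}{3g-2}$. Using Fibonacci conformal blocks, we construct in every genus a leaf made of unstable bundles whose general gap is $\frac{2g-2}{3g-2}$. This number is therefore the best constant in a theorem of Landesman and Litt, who obtained the constant $1$. In genus $2$ we also find the optimal rank: the foliation is nowhere tangent to the unstable strata up to rank $8$, and this fails in rank $9$ on every curve.
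\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Consider a compact Riemann surface $X$ of genus $g\geq2$ and an irreducible holomorphic connection $(E,\nabla)$ of rank $r$ on $X$. Varying the complex structure while keeping the monodromy fixed, we obtain a leaf of the isomonodromy foliation, of dimension $3g-3$. Suppose that $E$ is unstable, that is, not semistable, with Harder--Narasimhan slopes $\mu_1>\dots>\mu_\ell$. We attach two numbers to this situation:
\begin{itemize}
\item the \emph{gap} $\delta(E)=\max_i(\mu_i-\mu_{i+1})$;
\item the \emph{transversality index} $\tau(E,\nabla)$, which is the codimension, in the tangent space to the leaf, of the directions in which the Harder--Narasimhan filtration extends to first order.
\end{itemize}
We say that the leaf is \emph{tangent} to the Harder--Narasimhan stratum when $\tau=0$. For $g=r=2$ the unstable flat bundles are the Gunning bundles, and the transversality theorem of Heu and Loray \cite[Theorem 8.1]{HL} says that $\tau=3$. They deduce from it Hejhal's theorem \cite{Hejhal} in genus $2$. Our purpose is to find out how much transversality remains for other values of $g$ and $r$.

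{\bf Earlier work.}
Rank $2$ was studied in every genus by Heu \cite{Heu}, and the deformation theory in higher rank by Biswas, Heu and Hurtubise \cite{BHH}. Landesman and Litt \cite{LL} discovered that in large rank a whole leaf may consist of unstable bundles. They also proved that the general bundle of a leaf has gap at most $1$, and that it is semistable if $r<2\sqrt{g+1}$ \cite[Theorem 1.3.4 and Corollary 1.3.6]{LL}. In genus $2$ this means $r\le3$. Ramirez-Cote \cite{RC} obtained stability for $r<2\sqrt g$, and points out that sharp bounds are not known.

{\bf The optimal transversality index.}
For $0<\delta\le 2g-2$, set
\begin{equation}\label{taug}
\tau_g(\delta)=\begin{cases}
g-1+\lceil\delta\rceil&\text{if }\delta\ge1,\\[2pt]
\max\left(0,\ 3g-2-\left\lfloor\frac{2g-2}{\delta}\right\rfloor\right)&\text{if }\delta\le1.
\end{cases}
\end{equation}
Theorem \ref{main} states that \emph{$\delta(E)\ge\delta$ implies $\tau(E,\nabla)\ge\tau_g(\delta)$ in any rank, and that this bound is attained for every $\delta$ on every curve}. The theorem of Heu and Loray corresponds to $\tau_2(2)=3$. The bound is positive if and only if $\delta$ is larger than
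$$\delta_g:=\frac{2g-2}{3g-2}.$$
Hence the general bundle of any leaf has gap at most $\delta_g<\frac23$. The inequality itself is elementary: it follows the strategy of \cite{BHH,LL}, with a different count of sections.

{\bf Leaves at the threshold.}
A tangency at one point does not show that a leaf stays in the stratum, so a smaller constant might still hold for general bundles. Theorem \ref{leaf} rules this out: \emph{for every $g\ge2$ there is an irreducible leaf made of unstable bundles whose general gap is exactly $\delta_g$}. It comes from the Hodge structures on Fibonacci conformal blocks, due to Godfard \cite{Go}. As in \cite{LL}, the Hodge filtration is what destabilizes. The work consists in comparing it with the Harder--Narasimhan filtration.

{\bf Curves of genus $2$.}
In Section \ref{SecTwo} we return to the curves of \cite{HL} and make no assumption on the gap. Theorem \ref{two} states that \emph{in rank $r\le8$ no irreducible leaf is tangent to an unstable stratum at any point, whereas in rank $9$ tangencies occur over every curve}. In particular the general bundle of a leaf is semistable for $r\le8$.

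{\bf What remains open.}
We do not determine the smallest rank in which a whole leaf is unstable. In genus $2$ it lies between $9$ and $12$ (Remark \ref{twelve}). For $g\ge3$ our results are optimal with respect to the gap, and we make no such claim about the rank.

\section{Preliminaries on connections}

This section collects the constructions used throughout. We write $K$ and $T$ for the canonical and tangent bundles of $X$, and $\Hom$, $\End$ for bundles of homomorphisms. By \cite{NS}, tensor products of semistable (resp.\ polystable) bundles are semistable (resp.\ polystable).

\subsection{The second fundamental form}\label{SecSFF}

Let $0=F_0\subset F_1\subset\dots\subset F_\ell=E$ be the Harder--Narasimhan filtration, and let $\pp\subset\End E$ be the subbundle preserving it. The connection induces an $\OO$-linear map $\beta:T\to\End E/\pp$. The obstruction to extending the filtration along the isomonodromic deformation of class $v\in H^1(T)$ is the image of $v$ by
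$$H^1(\beta):H^1(T)\to H^1(\End E/\pp)$$
(see \cite[Sections 3 and 4]{BHH}). Thus $\tau(E,\nabla)=\rk H^1(\beta)$.

Each proper step $F=F_i$ gives a quotient $\beta_F:T\to\Hom(F,E/F)$ of $\beta$. It is nonzero since $\nabla$ is irreducible, and
\begin{equation}\label{step}
\tau(E,\nabla)\ge\rk H^1(\beta_F),\qquad \mu_{\max}(\Hom(F,E/F))=-(\mu_i-\mu_{i+1}).
\end{equation}

\subsection{The tangent bundle of the universal curve}

For a subspace $\Sigma\subset H^1(T)$, let
$$0\to T\to\TT_\Sigma\to\Sigma\otimes\OO\to0$$
be the extension whose coboundary is the inclusion of $\Sigma$. Then $H^0(\TT_\Sigma)=0$, and the kernel of $H^1(T)\to H^1(\TT_\Sigma)$ is $\Sigma$. For $\Sigma=H^1(T)$ we simply write $\TT$. This is the restriction to $X$ of the tangent bundle of $\mathcal M_{g,1}$, and its slope is $-\delta_g$.

\begin{lem}\label{stab}
A subbundle $R\subset\TT_\Sigma$ has degree at most $2-2g$ if it contains $T$, and at most $-\rk R$ otherwise. In particular $\TT_\Sigma$ is stable when its rank exceeds $2g-2$.
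\end{lem}

\begin{proof}
In the first case $R/T$ is a subsheaf of a trivial bundle. In the second case $R$ injects into $\Sigma\otimes\OO$, hence into $\OO^{\rk R}$ after a general projection. The cokernel has length $-\deg R$. The space $H^0(\OO^{\rk R})$ injects into it, because $H^0(R)=0$.
\end{proof}

\subsection{Projective connections and twists}\label{SecTwist}

Fix $x_0\in X$. A holomorphic connection on $\P E$ lifts to a logarithmic connection on $E$ whose only pole is $x_0$, with residue $-\mu(E)\,\mathrm{id}$. We call such a lift a \emph{projective connection}. Its second fundamental form is holomorphic, and its invariant subbundles have slope $\mu(E)$ by Fuchs' relation.

Suppose that its monodromy is completely reducible. Choose a stable bundle $U$ of slope $-\mu(E)$, with its projectively unitary connection \cite{NS}. Then $E\otimes U$ carries a holomorphic connection. By Chevalley's theorem on tensor products it is a direct sum of irreducible ones, and each summand becomes trace-free after twisting by a flat line bundle. The Harder--Narasimhan filtration of $E\otimes U$ is $(F_i\otimes U)$, and it is the direct sum of the filtrations of the summands. The bundle $U$ remains stable under isomonodromic deformation.

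\begin{lem}\label{build}
Let $G_1,\dots,G_\ell$ be stable bundles of strictly decreasing slopes, and let $\theta_i:G_i\to G_{i+1}\otimes K$ be nonzero maps for $i<\ell$. There is a bundle $E$ with Harder--Narasimhan quotients $G_i$, and a projective connection on $E$ which sends $F_i$ into $F_{i+1}\otimes K(x_0)$ and induces the $\theta_i$. Moreover the map $H^0(\pp\otimes K)\to\bigoplus_iH^0(\End G_i\otimes K)$ is onto.
\end{lem}

\begin{proof}
Since $X$ is a curve, any classes $\varepsilon_i\in H^1(\Hom(G_{i+1},G_i))$ are the successive extension classes of some filtered bundle $E$. The kernel $\mathfrak n$ of $\pp\to\bigoplus\End G_i$ has positive slopes, so $H^1(\mathfrak n\otimes K)=0$. This proves the last assertion. It also shows that the traces identify $H^1(\pp\otimes K)$ with $\C^\ell$.

Connections of the required form exist locally, and form a torsor under $\pp\otimes K$. With suitable normalizations of the Serre pairings, the $i$-th coordinate of the class of this torsor is
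$$\deg G_i-\mu(E)\rk G_i+\langle\varepsilon_i,\theta_i\rangle-\langle\varepsilon_{i-1},\theta_{i-1}\rangle,$$
where $\theta_0=\theta_\ell=0$. Indeed, the first two terms come from the Atiyah class of $G_i$ and from the pole, and the others from the diagonal blocks of $[\varepsilon,\theta]$. The numbers $\deg G_i-\mu(E)\rk G_i$ add up to zero, and the $\theta_i$ are nonzero. So we can choose the $\varepsilon_i$ to make all coordinates vanish.
\end{proof}

\section{Transversality in arbitrary rank and genus}

\subsection{A count of sections}

A globally generated bundle $G$ satisfies
\begin{equation}\label{gg}
h^0(G)\le\deg G+\rk G,
\end{equation}
since it contains $\OO^{\rk G}$ with a quotient of length $\deg G$.

\begin{lem}\label{count}
Let $W$ be a bundle with $\mu_{\max}(W)\le-\delta<0$, and let $\beta:T\to W$ be nonzero. There are positive integers $n\le\rk W$ and $e$ such that
$$\delta n\le e\le2g-2\qquad\text{and}\qquad\rk H^1(\beta)\ge g+e-n.$$
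\end{lem}

\begin{proof}
Let $L\subset W$ be the saturation of $\beta(T)$. It has degree $-e_0$ with $0<e_0\le2g-2$. The map $H^1(T)\to H^1(L)$ is onto and $H^0(W)=0$, so
\begin{equation}\label{exact}
\rk H^1(\beta)=h^1(L)-h^0(W/L)=g-1+e_0-h^0(W/L).
\end{equation}
Let $G\subset W/L$ be the subsheaf generated by the global sections. Its preimage in $W$ has rank $n=\rk G+1$ and degree $-e$, where $e=e_0-\deg G\le2g-2$. The assumption on $W$ gives $e\ge\delta n$. We conclude by inserting \eqref{gg} in \eqref{exact}.
\end{proof}

\subsection{The optimal bound}

By \eqref{step} and the lemma, the gap of an irreducible connection never exceeds $2g-2$.

\begin{thm}\label{main}
Let $X$ be any curve of genus $g\ge2$, let $0<\delta\le2g-2$, and define $\tau_g(\delta)$ by \eqref{taug}.
\begin{enumerate}
\item Every irreducible connection on $X$ with $\delta(E)\ge\delta$ satisfies $\tau(E,\nabla)\ge\tau_g(\delta)$.
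\item There is an irreducible trace-free connection on $X$ with $\delta(E)\ge\delta$ and $\tau(E,\nabla)=\tau_g(\delta)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Apply Lemma \ref{count} to $\beta_F$, for a step $F$ realizing the gap. If $\delta\ge1$, then $e-n\ge(\delta-1)n\ge\delta-1$. If $\delta\le1$, then
$$n-e\le e\left(\tfrac1\delta-1\right)\le\tfrac{2g-2}{\delta}-(2g-2).$$
As $e-n$ is an integer, the bound follows in both cases.

(2) We first choose a stable bundle $W$ of rank $n$ and degree $-e$, and a map $\beta:T\to W$, such that $e/n\ge\delta$ and $\rk H^1(\beta)=\tau_g(\delta)$.
\begin{itemize}
\item If $\tau_g(\delta)\ge g$, then $\tau_g(\delta)=g-1+\lceil\delta\rceil$. We take $n=1$, $e=\lceil\delta\rceil$ and $W=T(D)$, with $D$ effective of degree $2g-2-e$.
\item If $\tau_g(\delta)<g$, we take $n=3g-2-\tau_g(\delta)$, $e=2g-2$ and $W=\TT_\Sigma$, with $\dim\Sigma=n-1$. This bundle is stable by Lemma \ref{stab}.
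\end{itemize}
In both cases $\beta$ is the inclusion, and every subbundle of $W$ containing $\beta(T)$ has degree at most $-e$.

Lemma \ref{build} provides a projective connection on an extension $0\to\OO\to E\to W\to0$, with second fundamental form $\beta$. A nonzero invariant subbundle $R$ has slope $-e/(n+1)>\mu(W)$, so it does not inject into $W$. Hence $R\supset\OO$, and then $R/\OO\supset\beta(T)$. It follows that $\deg R\le-e$, which forces $R=E$. The connection is therefore irreducible.

Let $E'$ be an irreducible summand of $E\otimes U$, made trace-free as in Section \ref{SecTwist}. The two slopes of $E\otimes U$ are nonzero and $\deg E'=0$, so both occur in $E'$. Thus $\delta(E')=e/n\ge\delta$. The second fundamental form of $E'$ is a component of $\beta\otimes\mathrm{id}_U$, so its index is at most $\tau_g(\delta)$. Equality holds by (1).
\end{proof}

\begin{cor}\label{general}
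In an irreducible leaf, a Harder--Narasimhan stratum with gap $\delta$ has codimension at least $\tau_g(\delta)$. In particular, the consecutive slopes of the general bundle of the leaf differ by at most $\delta_g$.
\end{cor}

\begin{proof}
At a general point of a stratum the filtration extends along the stratum, so the tangent space lies in $\ker H^1(\beta)$. Moreover $\tau_g(\delta)>0$ for $\delta>\delta_g$.
\end{proof}

\begin{rem}
If $\delta(E)>2g-3$, the index is $3g-3$: the monodromy map is an immersion on the stratum. In genus $2$, the conclusion $\tau=3$ of \cite{HL} thus holds in every rank as soon as the gap exceeds $1$. By (2), it can fail when the gap equals $1$.
\end{rem}

\section{Leaves made of unstable bundles}

In this section we show that the constant $\delta_g$ of Corollary \ref{general} cannot be lowered.

\begin{thm}\label{leaf}
For every $g\ge2$ there is an irreducible representation of the genus $g$ surface group in some $\mathrm{SL}_r(\C)$ whose flat bundle is unstable for every complex structure, and has gap $\frac{2g-2}{3g-2}$ for a general one.
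\end{thm}

\subsection{Fibonacci conformal blocks}

Let $\Mb_{g,n}$ be the moduli stack of $5$-twisted stable curves. Its charts are obtained from those of the Deligne--Mumford compactification by taking a fifth root of the smoothing parameter of each node. The fibre of $\Mb_{g,n+1}\to\Mb_{g,n}$ over a curve $C$ is $C$ itself, with orbifold points of order $5$ at the nodes and marked points. An ordinary point has degree $1$, and an orbifold point has degree $\frac15$ on each branch.

The $\mathrm{SO}(3)$ modular functor of level $5$ assigns to colours $c_1,\dots,c_n\in\{0,1\}$ a flat bundle $V_g(c_1,\dots,c_n)$ on a finite gerbe over $\Mb_{g,n}$. The group of the gerbe acts by scalars. It has no effect on subsheaves or on rational degrees, and we omit it from the notation. We use a non-unitary Galois conjugate of this functor, through the following known properties.
\begin{enumerate}
\item[(F1)] $V_0(c_1,c_2,c_3)$ is zero if exactly one colour is $1$, and is a line otherwise. Points of colour $0$ can be forgotten. On a boundary stratum, $V$ is the direct sum, over the colourings of the nodes, of the tensor products of the blocks of the normalized components.
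\item[(F2)] The blocks carry polarized complex variations of Hodge structure, compatible with the isomorphisms of (F1). One may shift all bidegrees by $\sum_i\lambda(c_i)$, for any $\lambda:\{0,1\}\to\mathbb Q^2$ with $\lambda(0)=0$ \cite[Sections 1.1--1.3]{Go}.
\item[(F3)] $V_0(1,1,1,1)$ is the uniformizing variation of the hyperbolic orbifold $\Mb_{0,4}$, a sphere with three points of order $5$ \cite[Section 1.4]{DeM}. Its two Hodge bundles are thus lines of degrees $\pm\frac15$, and its Higgs field vanishes nowhere.
\end{enumerate}
We denote by $V^\nu$ the holomorphic Hodge bundle of bidegree $(p,q)$ with $p-q=\nu$. After a shift, $V_0(1,1,0)$ has $\nu=0$, and $\nu$ is then additive in (F1). At a boundary point of $\Mb_{0,4}$, the two summands of $V_0(1,1,1,1)$ have values of $\nu$ differing by $2$. Hence $V_0(1,1,1)$ has $\nu=\pm1$, and after complex conjugation we may assume $\nu=1$. The Hodge lines of $V_0(1,1,1,1)$ are then the \emph{upper} one, with $\nu=2$ and degree $\frac15$, and the \emph{lower} one, with $\nu=0$ and degree $-\frac15$. At a boundary point they correspond to the colours $1$ and $0$ of the node, respectively.

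For a curve $C$ with coloured marked points, let $V_C$ be the restriction of $V_g(c_1,\dots,c_n,1)$ to the fibre over $C$. For smooth curves $X$ without marked points, the $\P V_X$ form an isomonodromic family of flat projective bundles. Their monodromy is completely reducible by (F2).

\subsection{Slopes of the Hodge bundles}

We bound slopes by specialization. Take a one-parameter smoothing of a nodal curve $C$ whose total space, with its orbifold structure, is a smooth surface. The maximal destabilizing subbundle of $V^\nu$ on the generic fibre extends to a saturated subsheaf $\GG$ on the surface. This sheaf is reflexive, hence locally free, and it injects into $V^\nu$ on each normalized component of $C$. Its degree on the generic fibre is the sum of its degrees on these components. By semicontinuity, a bound for its slope is a bound for $\mu_{\max}(V^\nu)$ on the general curve.

\begin{lem}\label{zero}
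Let $C$ be a general pointed rational curve with $m\ge2$ points of colour $1$. Then $\mu_{\max}(V_C^\nu)\le\frac{\nu-1}5$ for all $\nu$.
\end{lem}

\begin{proof}
For $m=2$, $V_C$ is a line of degree $0$ with $\nu=1$. The case $m=3$ is (F3). For $m\ge4$ we forget the points of colour $0$ and argue by induction. Specialize to a curve $C_1\cup C_2$, where $C_1$ carries two marked points and $C_2$ is general.

On $C_2$ we have $V^\nu=A_2\oplus B_2$, according to whether the node has colour $1$ or $0$. The block of $C_1$ contributes $1$ or $0$ to $\nu$, respectively. The induction hypothesis for $m-1$ and $m-2$ gives
$$\mu_{\max}(A_2)\le\tfrac{\nu-2}5,\qquad\mu_{\max}(B_2)\le\tfrac{\nu-1}5.$$
On $C_1$ we have $V^\nu=A_1\oplus B_1$. Here $B_1$ is a sum of copies of the lower line, and $A_1$ is the sum of the remaining lines, which have degree $\frac15$ or $0$. The fibre of $V$ at the node is
$$\bigoplus_{a,b}V_0(1,1,a)\otimes V_0(a,1,b)\otimes V_0(b,1,\dots,1).$$
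In its piece of index $\nu$, both $A_1$ and $A_2$ are the part with $a=1$, and both $B_1$ and $B_2$ are the part with $a=0$.

Let $n=\rk\GG$. Let $k_i$ be the generic rank of $\GG|_{C_i}\to B_i$, and let $k\le k_i$ be the common rank of these two maps at the node. Then
$$\deg\GG|_{C_1}\le\frac{n-k_1}5-\frac{k_1}5\le\frac{n-2k}5.$$
The image of $\GG|_{C_2}$ in $B_2$ has colength at least $k_2-k$ in its saturation at the node. Therefore
$$\deg\GG|_{C_2}\le(n-k_2)\frac{\nu-2}5+k_2\frac{\nu-1}5-\frac{k_2-k}5=\frac{n(\nu-2)+k}5.$$
The sum is at most $n(\nu-1)/5$.
\end{proof}

\begin{cor}\label{slopes}
For a general curve $X$ of genus $g$, we have $\mu_{\max}(V_X^\nu)\le\frac{\nu-1}5$.
\end{cor}

\begin{proof}
Specialize to a general irreducible rational curve with $g$ nodes. By (F1), the pull-back of $V^\nu$ to the normalization $C$ is a sum of bundles $V_C^\nu$, each with an even number $m$ of points of colour $1$. The summand with $m=0$ vanishes, and Lemma \ref{zero} applies to the others.
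\end{proof}

\subsection{The first two Hodge bundles}

For $g=2$, the next statement reflects the complex hyperbolic structure on $\mathcal M_{2,1}$ found by Deroin and March\'e \cite{DeM}.

\begin{prop}\label{top}
Let $X$ be a general curve of genus $g$. Then $V_X^\nu=0$ unless $\nu$ is odd and at most $2g-1$. The bundle $V_X^{2g-1}$ is a line of degree $\frac{2g-2}5$, and
$$V_X^{2g-3}\simeq V_X^{2g-1}\otimes\TT.$$
\end{prop}

\begin{proof}
Choose a connected trivalent graph $\Gamma$ of genus $g$ without loops. Attaching a leg at the middle of an edge, we get a graph $\Gamma'$ with $2g-1$ vertices and $3g-2$ edges, and hence a point of $\Mb_{g,1}$.

\emph{Ranks.} The fibre of $V_g(1)$ at this point has a basis indexed by the colourings of $\Gamma'$ in which the leg has colour $1$ and no vertex has exactly one half-edge of colour $1$. The index $\nu$ counts the vertices with three half-edges of colour $1$. It is odd, by counting half-edges, and it equals $2g-1$ only for the constant colouring.

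If $\nu=2g-3$, all edges of colour $0$ join the same two vertices. There cannot be exactly two of them, by the vertex condition, nor three, since $\Gamma'$ is connected and has a leg. Thus $V^{2g-3}$ has a basis $(v_e)$ indexed by the $3g-2$ edges, where $e$ is the only edge of colour $0$ in $v_e$.

\emph{The Higgs field.} The coordinate axes at our point are obtained by smoothing one node $e$. Along such an axis, giving the colour $1$ to all other edges defines a summand $V_0(1,1,1,1)$, tensored with a constant line. By (F3), the Higgs field in this direction maps $V^{2g-1}$ onto $\C v_e$. So the Higgs field
$$\theta:T\Mb_{g,1}\to\Hom(V^{2g-1},V^{2g-3})$$
is invertible at this point, hence generically. For general $X$ it restricts to an injection of sheaves $\TT\to\Hom(V_X^{2g-1},V_X^{2g-3})$ of the same rank.

\emph{Degrees.} We compute on the curve with dual graph $\Gamma$. On the component of a vertex $w$, property (F1) gives the following lines. By the rank computation, they exhaust both bundles.
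\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|}
\hline
colouring of $\Gamma$ & number & $\nu$ & degree\\ \hline
constant, upper line & $1$ & $2g-1$ & $1/5$\\
constant, lower line & $1$ & $2g-3$ & $-1/5$\\
one edge of colour $0$, at $w$ & $3$ & $2g-3$ & $0$\\
one edge of colour $0$, away from $w$, upper line & $3g-6$ & $2g-3$ & $1/5$\\ \hline
\end{tabular}
\end{center}
On each of the $2g-2$ components, $V^{2g-1}$ has degree $\frac15$ and $\Hom(V^{2g-1},V^{2g-3})$ has degree $-\frac25-\frac35=-1$. The total degree of the latter is $2-2g=\deg\TT$, so the injection is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leaf}]
Let $X$ be general. The first step of the Hodge filtration is a line subbundle $F\subset V_X$ of degree $d=\frac{2g-2}5$. The next graded piece is stable of slope $d-\delta_g$, by Proposition \ref{top} and Lemma \ref{stab}. The remaining ones have $\mu_{\max}\le d-\frac45<d-\delta_g$, by Corollary \ref{slopes}. The first two Harder--Narasimhan slopes of the degree $0$ bundle $V_X$ are therefore $d$ and $d-\delta_g$.

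Apply Section \ref{SecTwist} to $\P V_X$. We obtain a completely reducible linear representation whose flat bundle has the same slopes as $V_X$, for every $X$. One of its irreducible summands has $\mu_1=d>0$ for general $X$. That summand has $\mu_2\le d-\delta_g$, so its general gap is $\delta_g$ by Corollary \ref{general}. It is unstable for all $X$, because instability is a closed condition. A twist by a character makes its determinant trivial.
\end{proof}

\section{Flat vector bundles over curves of genus $2$}\label{SecTwo}

From now on $X$ is any curve of genus $2$, so that $\delta_g=\frac12$ and $\TT$ has rank $4$.

\begin{thm}\label{two}
Every irreducible connection of rank at most $8$ on an unstable bundle over $X$ has $\tau\ge1$. There is an irreducible trace-free connection of rank $9$ on an unstable bundle over $X$ with $\tau=0$.
\end{thm}

We first list the obstructions to tangency, and then construct the example.

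\subsection{Inert maps}

Call a map $\beta:T\to W$ \emph{inert} if $H^1(\beta)=0$. Equivalently, $\beta$ extends to $\TT$. The following properties will be used repeatedly.
\begin{enumerate}
\item[(I1)] The composite of an inert map with any map $W\to W'$ is inert. If an inert map takes values in a subbundle $W'$ with $H^0(W/W')=0$, it is inert as a map to $W'$.
\item[(I2)] If $\mu_{\max}(W)<0$ and $W$ receives a nonzero inert map, then $\mu_{\max}(W)\ge-\frac12$ and $\rk W\ge3$. Indeed, Lemma \ref{count} gives $n\ge e+2$ with $e\in\{1,2\}$.
\end{enumerate}
For $p\in X$, the space $H^0(\TT(p))$ is the kernel of $H^1(T)\to H^1(T(p))$. This is the line $T_p^{\otimes2}$ of Schiffer variations at $p$, and these lines span $H^1(T)$. On $X\times X$, with coordinates $(x,p)$ and diagonal $\Delta$, we thus get a section $\sigma$ of $(\TT\boxtimes K^2)(\Delta)$. The polar part of $\sigma_p$ at $p$ spans $T_p$.

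An inert map $\beta$, once extended to $\TT$, sends $\sigma$ to a section $s$ of $(W\boxtimes K^2)(\Delta)$. Each $s_p\in H^0(W(p))$ has polar part $\beta(p)$.
\begin{enumerate}
\item[(I3)] If all $s_p$ lie in $W'(p)$ for a subbundle $W'$, then $\beta$ takes values in $W'$ and is inert as a map to $W'$. Indeed, $s_p$ shows that the Schiffer variation at $p$ vanishes in $H^1(W')$.
\end{enumerate}
We write $f$ for the class of $\{x\}\times X$. Two facts about the Jacobian will be needed.

\begin{lem}\label{mult}
Let $k\ge2$. There is no line bundle $L$ such that $L(kp)$ is effective of degree at most $1$ for general $p$.
\end{lem}

\begin{proof}
In degree $0$, the map $p\mapsto\OO(kp)$ would be constant. In degree $1$ we would have $L(kp)=\OO(z(p))$ for a map $z:X\to X$. Differentiating gives $z^*\omega=k\omega$ for all $\omega\in H^0(K)$. But $z$ is either constant or an automorphism of finite order.
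\end{proof}

If $F$ is stable of degree $1$, all its proper subsheaves have degree at most $0$. Those of degree $0$ are semistable, and the quotient bundles of degree $1$ are stable.

\begin{lem}\label{rigid}
Let $F$ be stable of degree $1$ and rank $2$ or $4$. In an irreducible family of subbundles $A_t\subset F$ of degree $0$ and rank at most $\frac12\rk F$, the line bundle $\det A_t$ is constant.
\end{lem}

\begin{proof}
Put $n=\rk F/\rk A_t\ge2$. Suppose first that $A_{t_1}\oplus\dots\oplus A_{t_n}\to F$ is injective for general $t_i$. Then $\det F\otimes\bigotimes_i\det A_{t_i}^{-1}$ is effective of degree $1$. If the $\det A_t^{-1}$ swept out a curve $Y\subset\Pic^0X$, then $Y+Y$ would lie in a translate of the theta divisor. That divisor would be invariant under infinitely many translations, which is absurd.

In the remaining case, note that a sum of subbundles $A_t$ has nonnegative degree. It is therefore semistable of degree $0$ when its rank is less than $\rk F$. If the $A_t$ are lines, they all lie in one such sum, and they are among its Jordan--H\"older factors.

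If the $A_t$ have rank $2$ and are not all equal, fix a general $t_0$. For general $t$, the intersection $A_t\cap A_{t_0}$ is a line of degree $0$, hence a Jordan--H\"older factor of $A_{t_0}$. The image of $A_t$ in $F/A_{t_0}$ is a line subbundle of degree $0$, whose class is constant by the case of lines.
\end{proof}

\subsection{Pairs of bundles without inert maps}

\begin{prop}\label{none}
Let $F$ and $Q$ be stable, with $\deg F=1$. Every inert map $\beta:T\to W=\Hom(F,Q)$ is zero in the following cases:
\begin{enumerate}
\item[(a)] $\rk F=2$, $\rk Q\le4$ and $\deg Q=0$;
\item[(b)] $\rk F=3$, $\rk Q=2$ and $\deg Q=0$;
\item[(c)] $\rk F=\rk Q=4$ and $\deg Q=-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that $\beta\ne0$.

(a) By (I2), $\rk Q\ge2$. The bundle $W$ is polystable of slope $-\frac12$, so the stable bundle $\TT$ is a direct summand of it. As $\TT^\vee\supset\OO^3$, there is a $3$-dimensional space $H$ of maps $Q\to F$. Nonzero proper quotients of $Q$ have positive degree, so each nonzero element of $H$ is injective or surjective.

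If $\rk Q=2$, the determinant is a quadratic map from $H$ to $H^0(\det F\otimes\det Q^{-1})$. The target has dimension at most $1$, so this map has a nontrivial zero, a contradiction.

If $\rk Q\ge3$, all nonzero elements of $H$ are surjective. On the ruled surface of rank one quotients of $F$, the map $Q\to H^\vee\otimes\OO(1)$ is then surjective. Its kernel has rank at most $1$. But the second Chern class of the kernel is $6\,c_1(\OO(1))^2=6$, a contradiction.

(b) Divide $s$ by the fibres $X\times\{p\}$ along which it vanishes. We obtain a map $s':F\to Q\otimes\Lambda$ on $X\times X$ with all $s'_p\neq0$, where $\Lambda=(\OO\boxtimes K^2(-D))(\Delta)$ and $D$ is effective of degree $d$. By (I3) and (I2), the $s_p$ span a subbundle of rank at least $3$. So $h^0(K^2(x-D))\ge3$ for general $x$, which gives $d\le1$.

If $s'$ were surjective, its kernel would be a line bundle with second Chern class
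$$3\Lambda^2-2\Lambda\cdot f=3(6-2d)-2(5-d)=8-4d\ne0.$$
Hence some $s'_p:F\to Q(p)$ is not surjective. Its image has positive degree and lies in a stable bundle of slope $1$, so it has rank $2$ and degree $1$. Its kernel is a line bundle $\lambda$ of degree $0$.

The restriction of $\beta$ to $\lambda$ is an inert map to $R=\Hom(\lambda,Q)$, which is stable of rank $2$ and degree $0$. Suppose it is nonzero, with saturated image $L$ of degree $-e<0$. The computation \eqref{exact} gives $h^0(R/L)=e+1$, which is impossible for a line bundle of degree $e>0$ on $X$. So $\beta$ vanishes on $\lambda$. By (I1) it is an inert map to $\Hom(F/\lambda,Q)$, contradicting (a).

(c) For general $p$, let $\rho$ be the rank of $s_p$, let $A_p\subset F$ be its kernel, and let $B_p(p)\subset Q(p)$ be its saturated image. Put $a=-\deg A_p\ge0$ and $b=\deg(Q/B_p)\ge0$. The determinant of $F/A_p\to B_p(p)$ shows that
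\begin{equation}\label{det}
\det A_p\otimes\det B_p\otimes\det F^{-1}(\rho p)\quad\text{is effective, of degree }\rho-2-a-b.
\end{equation}
In particular $\rho\ge2$. Exchanging $(F,Q)$ with $(Q^\vee,F^\vee)$ exchanges $a$ and $b$, so there are three cases.

\emph{Case $\rho\le3$ and $a=b=0$.} By Lemma \ref{rigid}, applied to $F$ and $Q^\vee$, both $\det A_p$ and $\det B_p$ are constant. Then \eqref{det} contradicts Lemma \ref{mult}.

\emph{Case $\rho=3$, $a=1$ and $b=0$.} Now $\det B_p$ is constant, so \eqref{det} gives $A_p^{-1}\simeq L(3p)$ for a fixed $L$. The kernel $\mathcal A$ of $s$ on $X\times X$ is a line bundle, with $\mathcal A^{-1}\simeq(L\boxtimes L')(3\Delta)$ for some $L'$. Put $d=\mathcal A^{-1}\cdot f$.

Since $F$ is semistable of slope $\frac14$, the class $\OO(1)+\frac14(\text{fibre})$ is nef on the bundle of lines in $F$ \cite[Theorem 3.1]{Mi}. The subsheaf $\mathcal A$ defines a map from $X\times X$ to that bundle outside a finite set. Therefore
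$$0\le\left(\mathcal A^{-1}+\tfrac14f\right)^2=2\left(\tfrac54d-18\right),$$
and $d\ge15$. On a general fibre $\{x\}\times X$, the bundle $F/\mathcal A$ has rank $3$ and degree $d$. It injects into $\mathcal B\otimes K^2(x)$, where $\mathcal B\subset Q_x\otimes\OO$ is the subbundle defined by the $B_p$. Thus $d\le15+\deg\mathcal B$, so $\deg\mathcal B=0$ and $\mathcal B$ is constant.

This means that $B_p=B$ does not depend on $p$. By (I3), $\beta$ is inert in $\Hom(F,B)$. But $\mu_{\max}(\Hom(F,B))\le-\frac13-\frac14$, which contradicts (I2).

\emph{Case $\rho=4$.} Let $L=\det Q\otimes\det F^{-1}$, of degree $-2$. Let $R^0$ and $R^1$ be the direct images of $(L\boxtimes\OO)(4\Delta)$ on the second factor. Then $R^0$ is a line bundle and $R^1$ is a torsion sheaf. Filtering by the order of the pole along $\Delta$, we get
$$\deg R^0-\operatorname{length}R^1=\sum_{k=1}^4\deg(L\otimes T^k)=-28.$$
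As $\det s$ is a nonzero section of $R^0\otimes K^8$, the length of $R^1$ is at least $12$.

On the other hand, the first direct image of a Poincar\'e bundle on $\Pic^2X$ is the structure sheaf of the reduced point $K$, and $p\mapsto L(4p)$ is an immersion. So this length is the number of points $p$ with $4p\in|K\otimes L^{-1}|$. Each of them has ramification weight at least $2$ for this linear series of degree $4$ and dimension $2$. By Pl\"ucker's formula the total weight is $18$. The length is thus at most $9$, a contradiction.
\end{proof}

\begin{lem}\label{three}
Let $P$ be stable of rank $3$ and degree $1$, let $M$ be semistable of degree $0$ and rank at most $2$, and let $\beta:T\to\Hom(P,M)$ be nonzero and inert. Then there is an exact sequence
$$0\to\lambda\oplus\lambda\to P\to\lambda'\to0,$$
with $\lambda,\lambda'$ line bundles of degrees $0,1$, such that $\beta$ vanishes on $\lambda\oplus\lambda$ and the two extension classes form a basis of $H^1(\Hom(\lambda',\lambda))$.
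\end{lem}

\begin{proof}
Suppose first that $\rk M=1$. Let $L\subset W=\Hom(P,M)$ be the saturated image of $\beta$, of degree $-e$ with $e\in\{1,2\}$. By \eqref{exact}, the rank $2$ bundle $W/L$ of degree $e-1$ has $e+1$ sections. The subsheaf they generate has degree at most $e-1$, since $W$ is stable. By \eqref{gg} it is all of $W/L$. A globally generated line bundle on $X$ cannot have degree $1$, so $e=1$ and $W/L\simeq\OO^2$. The coboundary $H^0(W/L)\to H^1(L)$ is bijective. Dualizing gives the statement, with $\lambda=M$.

If $\rk M=2$, then $M$ is not stable, by Proposition \ref{none}(b). Write $0\to M_1\to M\to M_2\to0$ with lines of degree $0$. If $\beta$ takes values in $\Hom(P,M_1)$, we apply the first case. Otherwise we apply it to the projection of $\beta$ to $\Hom(P,M_2)$, and get the sequence with $\lambda=M_2$. It remains to show that $\beta$ vanishes on $\lambda\oplus\lambda$.

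If not, its restriction to some copy of $\lambda$ is a nonzero map $T\to\xi:=M_1\otimes\lambda^{-1}$, which is onto on $H^1$. As $\beta$ is inert, the coboundary $H^0(\OO)\to H^1(\xi)$ of $M\otimes\lambda^{-1}$ must be onto. So $\xi\not\simeq\OO$ and the extension $M$ does not split.

For general $p$ we then have $h^0(\xi(p))=0$, hence $h^0(M\otimes\lambda^{-1}(p))\le1$. Therefore $s_p$ vanishes on some copy of $\lambda$. Moreover $s_p$ has rank $2$. Otherwise its image would be a line of positive degree in $M(p)$, necessarily $M_1(p)$, whereas its projection to $M_2(p)$ is nonzero. The determinant of $P/\lambda\to M(p)$ now contradicts Lemma \ref{mult} with $k=2$.
\end{proof}

\subsection{No tangency up to rank $8$}

\begin{proof}[Proof of the first assertion of Theorem \ref{two}]
Suppose that $E$ is unstable of rank at most $8$ and that $\tau=0$. The dual connection has the same properties. Group the Harder--Narasimhan quotients into a subbundle $P$ with positive slopes, a subquotient $M$ of slope $0$ (possibly zero), and a quotient $N$ with negative slopes.

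The map $\beta_P$ is nonzero and inert. Filter $\Hom(P,E/P)$ so that the quotients are the bundles $\Hom(F,Q)$, where $F$ and $Q$ run over the stable factors of $P$ and $E/P$. None of these quotients has a nonzero section. By (I1), one of them receives a nonzero inert map, and then $\mu(F)-\mu(Q)\le\frac12$ by (I2).

If $\deg Q<0$, then $1/\rk F+1/\rk Q\le\frac12$. This forces both ranks to be $4$ and the degrees to be $\pm1$, which Proposition \ref{none}(c) excludes. So $Q$ is a factor of $M$, and $\rk P\ge\rk F\ge2$. By duality $\rk N\ge2$, hence $1\le\rk M\le4$. Proposition \ref{none}(a) now gives $\rk F\ge3$. By duality $\rk N\ge3$, hence $\rk M\le2$.

After dualizing if necessary, we may assume that $\rk P=3$. Then $P=F$ is stable of degree $1$. As $\rk N\le4$, we have $\mu_{\max}(\Hom(P,N))\le-\frac13-\frac14$. By (I2) and (I1), $\beta_P$ is an inert map to $\Hom(P,M)$.

Let $S=\lambda\oplus\lambda\subset P$ be given by Lemma \ref{three}, with extension classes $\varepsilon_1,\varepsilon_2$. We have $\nabla S\subset P\otimes K$. Let $(\eta_1,\eta_2):S\to\lambda'\otimes K$ be the induced map. Composing $\nabla$ with local projections $P\to S$ gives local connections on $S$. Up to sign, their differences represent the matrix
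$$\big(\langle\varepsilon_i,\eta_j\rangle\big)\in H^1(\End S\otimes K)\simeq\mathrm{Mat}_2(\C).$$
This matrix is thus the Atiyah class of $S$, which vanishes because $\deg\lambda=0$. The $\varepsilon_i$ form a basis, so $\eta_1=\eta_2=0$ by Serre duality. Hence $S$ is invariant, contradicting irreducibility.
\end{proof}

\subsection{A tangency in rank $9$}

\begin{proof}[Proof of the second assertion of Theorem \ref{two}]
Fix $q\in X$ and a general line $l\subset\TT_q$. Let $N\supset\TT$ be the positive elementary transformation along $l$. It has rank $4$ and degree $-1$.

The bundle $N$ is stable. Indeed, a subbundle of nonnegative degree would meet $\TT$ in a subbundle of degree at least $-1$. By Lemma \ref{stab}, the latter is a line of degree $-1$ with a nonzero map to $\OO$. It is therefore the image of some $\sigma_p:\OO(-p)\to\TT$, and its fibre at $q$ must be $l$. These fibres only describe a curve in $\P\TT_q$, which the general $l$ avoids.

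We have $N/T\simeq\OO(q)\oplus\OO^2$. Put $P=N^\vee$, and let $S\simeq\OO^2\subset P$ be dual to the trivial quotient. We claim that $H^0(P/S)=0$. The dual of $P/S$ is the preimage $I\subset N$ of $\OO(q)$. It contains $\TT_{\C v}$, where $v$ spans the image of $l$ in $H^1(T)=(\mathrm{Sym}^2H^0(K))^\vee$. As $v$ is general, the product $v:H^0(K)\to H^1(\OO)$ is bijective. So every map $I\to\OO$ vanishes on $T$. It then factors through $\OO(q)$, and is zero.

Apply Lemma \ref{build} to $(G_1,G_2,G_3)=(P,\OO,N)$. For both $\theta_1$ and $\theta_2$ we take the inclusion of $T$ in $N=\Hom(P,\OO)=\Hom(\OO,N)$. We get a holomorphic connection $\nabla_0$ on a bundle $E$ of rank $9$ with trivial determinant. Both $\theta_i$ extend to $\TT$. So every connection in the affine space $\nabla_0+H^0(\pp\otimes K)$ has $\tau=0$. Let us show that the general one is irreducible.

Let $R$ be a nonzero proper invariant subbundle, with graded pieces $R_1\subset P$, $R_2\subset\OO$ and $R_3\subset N$. Their degrees add up to $0$.
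\begin{itemize}
\item If $R_2=0$, then $R_1\subset\ker\theta_1=S\oplus\OO(-q)$. This forces $R_3=0$, and $R$ is a trivial subbundle of $S$.
\item If $R_2\ne0$, then $R_3\ne0$, which forces $R_1=P$ and $R_2=\OO$. The annihilator of $R$ is then of the first kind for $E^\vee$, whose graded data are those of $E$ up to sign.
\end{itemize}
The trivial subbundles $R\subset S$ of rank $j\in\{1,2\}$ form a family of dimension at most $1$. It is therefore enough to show that preserving a given one is a condition of codimension at least $2$.

By the last assertion of Lemma \ref{build}, this condition, if it can be met, has codimension equal to the rank of $H^0(\End P\otimes K)\to H^0(\Hom(R,P/R)\otimes K)$. The Serre dual of this map is
$$H^1(\Hom(P/R,R))\to H^1(\End P).$$
Its source has dimension $j(5-j)$. The bundle $P/R$ is stable, and $h^0(P/R)=2-j$ by the claim. So the kernel has dimension at most
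$$h^0(\End R)+h^0(\End(P/R))+h^0(\Hom(R,P/R))-1=j^2+j(2-j)=2j.$$
The rank is at least $j(3-j)=2$, as required. Finally, adding a scalar $1$-form makes the connection trace-free.
\end{proof}

\begin{rem}\label{twelve}
By Theorem \ref{two}, an irreducible leaf made of unstable bundles has rank at least $9$ in genus $2$. There is one of rank at most $12$.

To see this, give the weight $\frac38$ to five branch points of $X\to\P^1$, and the weight $\frac18$ to a moving point. The hypergeometric local system of Deligne and Mostow \cite{DM} has Hodge numbers $(1,3)$, and its period map to the $3$-ball is immersive. Since $\frac38+\frac18=\frac12$, the monodromy of the moving point around the five others has order $2$. So its pull-back defines an isomonodromic family of projective connections on bundles $E\to X$ of rank $4$. The Hodge line destabilizes $E$, because the period map is not constant. Then $\Lambda^2E$ is unstable of rank $6$, with slope in $\frac12\mathbb Z$. We apply Section \ref{SecTwist} to it with $\rk U\le2$, and keep an irreducible summand which is unstable for general $X$.

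We do not know whether such leaves exist in ranks $9$, $10$ and $11$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BHH} I. Biswas, V. Heu and J. Hurtubise, \emph{Isomonodromic deformations of logarithmic connections and stability}, Math. Ann. 366 (2016), 121--140.

\bibitem{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem{DeM} B. Deroin and J. March\'e, \emph{Toledo invariants of Topological Quantum Field Theories}, arXiv:2207.09952.

\bibitem{Go} P. Godfard, \emph{Hodge structures on conformal blocks}, arXiv:2406.07459.

\bibitem{Hejhal} D. A. Hejhal, \emph{Monodromy groups and linearly polymorphic functions}, Acta Math. 135 (1975), 1--55.

\bibitem{Heu} V. Heu, \emph{Stability of rank 2 vector bundles along isomonodromic deformations}, Math. Ann. 344 (2009), 463--490.

\bibitem{HL} V. Heu and F. Loray, \emph{Flat rank 2 vector bundles on genus 2 curves}, arXiv:1401.2449.

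\bibitem{LL} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024), 683--729.

\bibitem{Mi} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, in: Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987), 449--476.

\bibitem{NS} M. S. Narasimhan and C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965), 540--567.

\bibitem{RC} A. Ramirez-Cote, \emph{Stabilizing parabolic vector bundles}, arXiv:2611.19219.

\end{thebibliography}

\end{document}
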